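\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Run}{\textnormal{\textsc{Run}}}
\newcommand{\Step}{\textnormal{\textsc{Step}}}
\newcommand{\dn}[1]{#1^{\downarrow}}
\newcommand{\up}[1]{#1^{\uparrow}}

\title{Layered Search Without Broad Sight:\\Selecting from a Heap on Foot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In layered graph traversal, an agent is shown each layer as a whole. We ask what a search costs when the agent must walk to every node it wants to see. For trees whose layers are given by an arbitrary increasing priority, this is the explorable heap selection problem of Karp, Saks and Wigderson (1986): find the $n$-th smallest key of an unknown binary heap, paying for each edge walked. We prove that its deterministic complexity is $\Theta(n\log n)$. The best earlier bounds we know of are $n\,2^{\Ocal(\sqrt{\log n})}$ for deterministic and $\Ocal(n\log^3 n)$ for randomized algorithms, both obtained with small memory. Our lower bound holds with unlimited memory. With only $\Ocal(\log n)$ words of memory, we achieve $\Ocal(n\log^3 n)$ deterministically and $\Ocal(n\log^2 n)$ with randomization.
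\end{abstract}

\section{Introduction}

How far an agent must walk in an unknown environment depends on how much it can see. In layered graph traversal \cite{PY91}, a layer is displayed in full as soon as the agent reaches the previous one. Bai, Coester and Cosson \cite{BCC25} call such an agent \emph{broad-sighted}. They prove that it can cross an unweighted graph of width $w$ at an expected cost of $\Ocal(\log^2 w)$ per layer. A robot, or a solver working through a search tree, has no such view and learns about a node only by going there. The most it can hope for is to cover the first layers at a cost proportional to the number of nodes in them. We determine how close a deterministic agent can come to this on trees, when the layers are the level sets of an arbitrary priority that grows away from the source.

\paragraph{Problem setting.} The question was formalized by Karp, Saks and Wigderson \cite{KSW86} and is now called \emph{explorable heap selection} \cite{BDHK23}. The nodes of the infinite complete binary tree carry distinct real keys, and each key is larger than that of the parent. An agent starts at the root and sees only the key of the node it occupies. A \emph{move} takes it to the parent, the left child or the right child. Given $n\geq 2$, it must output the $n$-th smallest key using as few moves as possible. Memory is counted in \emph{words}, each holding a key or an integer of $\Ocal(\log n)$ bits. Randomized algorithms must always be correct, and their expected cost is measured on a heap fixed in advance.

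If the answer were known, a depth-first search could confirm it in $\Ocal(n)$ moves. Without it, the agent cannot tell which of its visits are needed. Best-first search, which always continues at the smallest open key, wastes no visits. However, it makes $\Omega(n^2)$ moves when the small keys alternate between two paths.

\paragraph{Our results.} We settle the deterministic complexity of the problem. It can be solved in $\Ocal(n\log n)$ moves (Theorem~\ref{thm:upper}), and every deterministic algorithm needs $\Omega(n\log n)$ moves, whatever its memory (Theorem~\ref{thm:lower}). We know of no earlier deterministic algorithm with $n\,\mathrm{polylog}\,n$ moves, and of no earlier superlinear lower bound without a memory restriction.

The optimal algorithm uses $\Ocal(n)$ words, whereas \cite{KSW86,BDHK23} were concerned with small memory. We therefore give a second algorithm, which uses $\Ocal(\log n)$ words and improves on both the deterministic and the randomized bound in that regime (Theorem~\ref{thm:memory}).

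\begin{center}
\begin{tabular}{llll}
\toprule
 & Type & Moves & Words of memory\\
\midrule
\cite{KSW86} & deterministic & $n\,2^{\Ocal(\sqrt{\log n})}$ & $\Ocal(\log^{2.5} n)$\\
\cite{KSW86} & randomized & $n\,2^{\Ocal(\sqrt{\log n})}$ & $\Ocal(\sqrt{\log n})$\\
\cite{BDHK23} & randomized & $\Ocal(n\log^3 n)$ & $\Ocal(\log n)$\\
\cite{BDHK23} & randomized & $\Omega(n\log n/\log\log n)$ & $\Ocal(\log n)$\\
\midrule
Theorem~\ref{thm:upper} & deterministic & $\Ocal(n\log n)$ & $\Ocal(n)$\\
Theorem~\ref{thm:lower} & deterministic & $\Omega(n\log n)$ & unlimited\\
Theorem~\ref{thm:memory} & deterministic & $\Ocal(n\log^3 n)$ & $\Ocal(\log n)$\\
Theorem~\ref{thm:memory} & randomized & $\Ocal(n\log^2 n)$ & $\Ocal(\log n)$\\
\bottomrule
\end{tabular}
\end{center}

Two gaps remain. We do not know whether $\Ocal(n\log n)$ moves are possible with logarithmic memory. We also do not know whether a randomized algorithm with unlimited memory can make $o(n\log n)$ moves.

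\paragraph{Applications: A* on foot and branch-and-bound.} Many search procedures process a tree in the order of a priority that never decreases along a path. For A* with a consistent heuristic, the priority is the distance from the source plus the estimated distance to the goal. A robot that runs A* in unknown terrain has to walk between the nodes it examines \cite{FSB04}. For branch-and-bound, the priority is the value of a relaxation, and travel models the cost of turning one subproblem into another \cite{KSW86,BDHK23}. Our algorithm extends to such trees, with arbitrary degrees and no knowledge of $n$ (Appendix~\ref{ap:general}). For every priority threshold at once, it visits all nodes up to the threshold within $\Ocal(m\log m)$ moves, where $m$ is the number of edges incident to those nodes.

\subsection{Discussion of techniques}

\paragraph{Tracking a single node.} Call the $n$ nodes of smallest key \emph{good}. The agent cannot recognize good nodes, and unexplored ones may be scattered over the whole frontier. We order the frontier from left to right and only ever expand a \emph{record}, a node whose key is smaller than all frontier keys to its left. A record is good exactly when it is not to the left of the leftmost good frontier node $x^*$. All the uncertainty that matters is thus the position of $x^*$ on a line, and $x^*$ only moves to the right.

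\paragraph{Achieving $\boldsymbol{\Ocal(n\log n)}$.} The algorithm keeps a pointer on this line, which drifts to the left. It also sweeps windows to the right of the pointer, giving each length scale an equal share of its time, as in the restart schedule of \cite{LSZ93}. Each expansion in a sweep pulls the pointer to the right. Such an expansion either finds a good node or brings the pointer closer to $x^*$. One potential function measures both kinds of progress, and its total range is $\Ocal(n)$. The only logarithmic factor is the number of scales.

\paragraph{Why the logarithm is necessary.} The adversary gives each new node a key just above those it currently regards as good. It can then disown any amount of recent work, by placing all later keys below it. It hides this work behind nested corridors of lengths $4,16,64,\dots$, and disowns it whenever the agent stays too long behind one corridor. A new set of corridors then has to be built, but it has fewer nodes than were just disowned. As a result, the agent walks $\Omega(n)$ steps in corridors of each length. The recursive use of two branches, one of which is cut off, is in the spirit of the lower bounds for layered graph traversal \cite{FFK98,BCR23}.

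\paragraph{Saving memory.} As in \cite{KSW86,BDHK23}, we describe explored regions by threshold keys and test a threshold by a truncated depth-first search. As in \cite{BDHK23}, we increase the rank geometrically and use binary search among candidate keys. The recursion is different. Instead of recursing into the many subtrees below the frontier, we cut the depth-first tour into two halves, run only one half at a time, and interrupt it according to the number of moves it has used.

\subsection{Related work}

Layered graph traversal originates in \cite{PY91}. For weighted graphs of width $w$, its competitive ratio is $\Theta(2^w)$ for deterministic algorithms \cite{FFK98,CT26} and $\Theta(w^2)$ for randomized ones \cite{BCR22,BCR23}. The unweighted case \cite{BCC25} is closely related to tree exploration by a team of agents, for which a polylogarithmic competitive ratio was obtained recently \cite{CM26}. Our results concern a single agent with less information and do not change these ratios.

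\textit{Selection.} When jumping between known nodes is free, the $n$-th smallest key of a heap can be found in $\Ocal(n)$ time \cite{Fre93}. Theorem~\ref{thm:lower} separates this model from the one with travel. The earlier lower bound of \cite{BDHK23} rests on the difficulty of selection with limited storage, a subject going back to \cite{MP80}.

\textit{Search by a mobile agent.} When the priority is the hop distance from the source, our question becomes the treasure hunt problem \cite{ABRS99}. In any graph, a target at distance $d$ can be found at a cost $\Ocal(\log d)$ times the number of edges within that distance \cite{BDLP23}. That algorithm relies on the priorities being distances, while ours only compares keys. Conversely, our lower bound needs general keys and does not apply to treasure hunt. Tree search guided by possibly incorrect distance predictions is studied in \cite{BCGL23}.

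\subsection{Notations and preliminaries}

\textit{Good nodes.} The $n$ nodes of smallest key are \emph{good} and all others are \emph{bad}. The good nodes form a subtree containing the root.

\textit{The tour.} Every node $v$ has two \emph{tokens} $\dn v$ and $\up v$, which stand for entering and leaving it. Tokens are ordered as in a depth-first search: first $\dn v$, then the tokens of the left subtree, then those of the right subtree, and finally $\up v$. A node $u$ is \emph{left of} $v$ if $\dn u$ precedes $\dn v$. For a subtree $X$ containing the root, the \emph{tour} of $X$ is the ordered set of its tokens. Consecutive tokens of a tour belong to nodes at distance at most $2$. The agent is \emph{at} a token when it is at the corresponding node.

\textit{The frontier.} The \emph{frontier} of a finite subtree $X$ consists of the nodes outside $X$ whose parent is in $X$. The whole subtree of a frontier node falls between two consecutive tokens of $X$, and the frontier node is within distance $2$ of both.

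\section{Algorithm and analysis}\label{sec:upper}

The algorithm maintains an explored subtree $X$, initially the root alone, and knows the keys of its frontier. To \emph{expand} a frontier node is to walk there, read the keys of its children and add it to $X$. A frontier node is a \emph{record} if its key is smaller than the keys of all frontier nodes left of it. The \emph{coordinate} $z(u)$ of a frontier node $u$ is the number of tokens of $X$ that follow $\dn u$. Coordinates are nonincreasing from left to right. The algorithm also keeps an integer pointer $b$, initially $0$.

For $R$ a power of two, the procedure $\Run(R)$ is defined as follows.
\begin{itemize}
\item If $R=1$, perform a \emph{unit step}. Expand the rightmost record $u$ with $b-10\le z(u)\le b$, if there is one. Then increase $b$ by $1$.
\item If $R\ge2$, perform a \emph{sweep} and then call $\Run(R/2)$ twice. For the sweep, let $W$ consist of the frontier nodes $u$ that currently satisfy
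\[
b-12R\le z(u)\le b-2R,
\]
together with their descendants. Up to $R$ times, expand the leftmost record in $W$, ending early if there is none. If $k$ nodes were expanded, decrease $b$ by $2k$.
\end{itemize}
The algorithm calls $\Run(R_0)$, where $R_0$ is the smallest power of two that is at least $10n$. It stops as soon as $n$ keys of $X$ are smaller than all frontier keys. This happens exactly when $X$ contains all good nodes. It then outputs the $n$-th smallest key of $X$.

\begin{theorem}\label{thm:upper}
The algorithm finds the $n$-th smallest key in $\Ocal(n\log n)$ moves. It visits $\Ocal(n)$ distinct nodes and uses $\Ocal(n)$ words of memory.
\end{theorem}

\textit{Proof sketch.} Until the algorithm stops, the frontier contains a good node. Let $x^*$ be the leftmost one, let $y=z(x^*)$, and let $G$ be the number of good nodes in $X$. We call $b-y$ the \emph{lag} and use the potential
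\begin{equation}\label{eq:potential}
\Psi=10\,G-2y-|b-y|.
\end{equation}
Clearly $\Psi<10n$. We show that $\Run(R)$ raises $\Psi$ by at least $R$ whenever the lag is at most $10R$ at its start. A lag of order $R$ is dealt with by the sweep, and a smaller lag is left to the two recursive calls. Hence $\Run(R_0)$ cannot be completed before the algorithm stops. The number of moves satisfies the same recurrence as merge sort.

In the lemmas below, we consider only stretches of the execution at whose end some good node is still outside $X$, so that $\Psi$ is defined throughout. We write $\Delta\Psi$ for its change over the stretch. The \emph{advance} of an expansion is the amount by which it decreases $y$, or $0$ if $y$ does not decrease. The advance $D$ of a stretch is the sum of the advances of its expansions.

\subsection{Expanding a record}

The node $x^*$ is itself a record, because all frontier nodes left of it are bad.

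\begin{lemma}\label{lem:expand}
Suppose that a record $u$ is expanded while $b$ stays fixed. If $u$ is left of $x^*$, then $x^*$, $y$ and $\Psi$ do not change. Otherwise $u$ is good, $x^*$ does not move to the left, and $\Delta\Psi\ge4+D$.
\end{lemma}
\begin{proof}
If $u$ is left of $x^*$, then $u$ and its children are bad, and the two new tokens precede those of $x^*$. So $x^*$, $G$ and $y$ are unchanged.

If $u$ is right of $x^*$, then its key is smaller than that of $x^*$, so it is good. In this case $x^*$ is unchanged and $y$ increases by $2$. If $u=x^*$, then the new $x^*$ is either a child of $u$, with coordinate $y+1$, or an old frontier node right of $u$, with coordinate at most $y$. In both cases $G$ increases by $1$ and the change $\Delta y$ is at most $2$. Thus $\Delta\Psi\ge10-2\Delta y-|\Delta y|$. This is at least $4$ if $\Delta y\geq0$, and equals $10+D$ if $\Delta y<0$.
\end{proof}

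\subsection{Sweeps and unit steps}

\begin{lemma}\label{lem:sweep}
If the sweep of $\Run(R)$ expands $k$ nodes, then $\Delta\Psi\ge2k+D$. If moreover the lag at its start lies in $[2R,10R]$, then $\Delta\Psi\ge2R$.
\end{lemma}
\begin{proof}
Let $b$ and $y$ denote the values at the start. Since $\Psi$ depends only on the current state, we may account for the decrease of $b$ before the expansions.

If $b-y\ge2R$, then decreasing $b$ by $2k\le2R$ raises $\Psi$ by exactly $2k$. By Lemma~\ref{lem:expand}, the expansions add at least $D$. If $b-y<2R$, then $x^*$ is left of all of $W$. The expansions therefore add at least $4k+D$, and the decrease of $b$ loses at most $2k$. This proves the first claim.

The second claim follows if $k=R$, so suppose that $k<R$. Then $W$ contains no record at the end. The node $x^*$ started in $W$, never moves left, and is always a record. Hence it ends right of $W$, at an old frontier node of coordinate less than $b-12R$. That coordinate is not affected by expansions in $W$. Since $y\ge b-10R$, we get $D>2R$.
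\end{proof}

\begin{lemma}\label{lem:unit}
A unit step satisfies $\Delta\Psi\ge D-1$. If the lag at its start is at most $10$, then $\Delta\Psi\ge1$.
\end{lemma}
\begin{proof}
Increasing $b$ loses at most $1$, so the first claim follows from Lemma~\ref{lem:expand}. If the lag lies in $[0,10]$, then $x^*$ is one of the records under consideration. The rightmost of them is therefore not left of $x^*$, and $\Delta\Psi\ge3$. If the lag is negative, then every record under consideration is right of $x^*$. Either one is expanded and $\Delta\Psi\geq 3$, or the only change is that $b$ gets closer to $y$ and $\Delta\Psi=1$.
\end{proof}

\subsection{The recursion}

A call $\Run(R)$ contains $R$ unit steps. Summing the first claims of Lemmas~\ref{lem:sweep} and~\ref{lem:unit} over the call gives
\begin{equation}\label{eq:always}
\Delta\Psi\ge 2K+D-R,
\end{equation}
where $K$ is the number of expansions made in its sweeps.

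\begin{lemma}\label{lem:run}
If the lag is at most $10R$ at the start of $\Run(R)$, then $\Delta\Psi\ge R$.
\end{lemma}
\begin{proof}
We use induction on $R$. The case $R=1$ is Lemma~\ref{lem:unit}, so let $R\geq2$.

If the initial lag is at least $2R$, then the sweep gains at least $2R$ by Lemma~\ref{lem:sweep}. Each recursive call loses at most $R/2$ by \eqref{eq:always}, and the claim follows. If the advance of the whole call is at least $2R$, the claim follows directly from \eqref{eq:always}.

In the remaining case, the initial lag and the advance are both less than $2R$. When either recursive call starts, $b$ has increased by at most $R/2$ and $y$ has decreased by less than $2R$. The lag is then less than $4.5R\le10\cdot(R/2)$. By induction each call gains at least $R/2$, and the sweep loses nothing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Initially $G=y=1$ and $b=0$, so the lag is $-1$ and $\Psi=7$. If $\Run(R_0)$ were completed with a good node outside $X$, Lemma~\ref{lem:run} would give $\Psi>R_0\ge10n$, which is impossible. So the algorithm stops with the correct answer.

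The summation behind \eqref{eq:always} also applies to all sweeps and unit steps completed before the stop. It shows that these sweeps make at most $5n+R_0/2$ expansions. The unit steps and the last, interrupted sweep add at most $2R_0$ more. This gives the bounds on visited nodes and memory.

It remains to count moves. Number the tokens of $X$ from the end of the tour. Between operations, the agent waits at the token whose number is closest to $b$. A unit step then takes $\Ocal(1)$ moves. In a sweep with $W\neq\emptyset$, the agent reaches $W$ after $\Ocal(R)$ tokens. Expanding the leftmost record of $W$ creates no record to its left, so the agent crosses $W$ only once, from left to right. The sweep adds at most $2R$ tokens and changes $b$ by at most $2R$. Hence crossing $W$ and returning to the new waiting token also take $\Ocal(R)$ moves. The cost of $\Run(R)$ thus satisfies $C(R)\le2C(R/2)+\Ocal(R)$, and $C(R_0)=\Ocal(n\log n)$.
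\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Let $n\ge40$ and $h=\lfloor\log_4(n/10)\rfloor$. For every deterministic algorithm, there is a heap on which it makes at least $hn/10$ moves.
\end{theorem}

\subsection{The adversary}

\textit{Gadgets.} A \emph{gadget of level $0$} at a node $u$ is the infinite path of left children starting at $u$. For $j\ge1$, a \emph{gadget of level $j$} at $u$ consists of the \emph{fork} $u$ and two \emph{wings}, one for each child of $u$. A wing consists of a \emph{corridor}, which is a path of $4^j$ nodes descending from that child, and a gadget of level $j-1$ at the left child of the last corridor node. The fork, the wings and the corridors are said to have level $j$.

Let $s_j$ be the total number of forks and corridor nodes in a gadget of level $j$, including its subgadgets. Then $s_0=0$ and $s_j=1+2\cdot4^j+2s_{j-1}$, so by induction
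\begin{equation}\label{eq:size}
s_j\le5\cdot4^j.
\end{equation}

The adversary begins by \emph{planting} a gadget of level $h$ at the root. This makes the gadget \emph{active}, together with its wings and subgadgets. Later, an active gadget may be replaced by a new one of the same level, planted further down in the subtree of its fork. So at all times there is one active gadget of level $h$, and each active wing of level $j$ has one active gadget of level $j-1$ somewhere below its corridor. An unvisited node is \emph{planned} if it belongs to an active gadget.

\textit{Keys.} Every visited node is \emph{live} or \emph{dead}. The root is live. When a planned node is first visited, it becomes live, and receives a key above all live keys and below all dead keys. When any other node is first visited, it becomes dead, and receives a key above all keys so far.

\textit{Cuts.} The \emph{territory} of a wing is the whole subtree rooted at its first corridor node. A \emph{sojourn} in a wing is a maximal period during which the wing is active and the agent is in its territory. The \emph{load} of a sojourn is the number of currently live nodes that were first visited during it.

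When the load of a sojourn in a wing of level $j$ reaches $5\cdot4^j$, the adversary makes a \emph{cut of level $j$}. If this happens at several levels at once, it takes the highest. A cut has three steps.
\begin{enumerate}
\item The $5\cdot4^j$ nodes counted by the load become dead.
\item The adversary picks a planned node $u$ of minimum depth in the other wing of the same gadget.
\item It deactivates this gadget, with all its wings and subgadgets, and plants a new gadget of level $j$ at $u$.
\end{enumerate}
The node $u$ exists because an active wing contains an infinite path. Loads grow by one at a time, so a load at level $j$ never exceeds $5\cdot4^j$. The game ends as soon as there are $n$ live nodes, before any further cut.

\begin{lemma}\label{lem:adversary}
At all times, the assigned keys can be extended to a heap. Moreover, a correct algorithm cannot stop before the game ends.
\end{lemma}
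\begin{proof}
We maintain two invariants.
\begin{enumerate}[label=(\alph*)]
\item Live keys increase in the order of first visits, and are smaller than all dead keys.
\item Every ancestor of a planned node is live or planned.
\end{enumerate}
First visits preserve both. A cut kills the most recently visited live nodes, so it preserves (a). For (b), consider the node $u$ picked in a cut. By (b) and the minimality of its depth, its parent is live. Hence all its proper ancestors are live, and the cut spares them because they lie outside the territory that was cut. So (b) holds for the new gadget. All other remaining planned nodes lie outside the subtree of the old fork, and no node outside that subtree changes its status.

By (b), a planned node has a live parent when it is first visited. Every key is therefore larger than the key of the parent. Giving large keys to the unvisited nodes yields a heap.

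Suppose that the algorithm stops while there are fewer than $n$ live nodes. Take a planned node of minimum depth, whose parent is live. Give a path of $n$ nodes descending from it increasing keys between the live and the dead ones, and give large keys to all other unvisited nodes. The $n$-th smallest key lies on this path, and can be chosen to differ from the output.
\end{proof}

\subsection{Counting moves}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The algorithm is deterministic, so it repeats the moves of the game on any heap that extends the assigned keys. If the game lasts for $hn$ moves, we are done. By Lemma~\ref{lem:adversary}, we may thus assume that it ends with $n$ live nodes.

Each node that ever becomes live keeps the role it had at its first visit: a fork or a corridor node of some level, or a node of an infinite path. Fix $j\in\{1,\dots,h\}$, and let $M_j$ be the number of moves that end at a corridor node of level $j$. No move is counted for two values of $j$, so it suffices to show that $M_j\ge n/10$.

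The \emph{final load} of a sojourn is its load when it ends, measured just before the cut if it is ended by one. Let $Y_j$ be the sum of the final loads of all sojourns at level $j$. These sojourns are disjoint in time. Each begins with the agent entering the corridor from the fork, because gadgets are planted in unvisited subtrees.

Consider a sojourn with final load $\ell\le5\cdot4^j$. If the agent reaches the last corridor node during it, then at least $4^j\ge\ell/5$ of its moves end in the corridor. If not, then all $\ell$ counted nodes are corridor nodes, and at least $\ell$ moves end in the corridor. Hence
\begin{equation}\label{eq:toll}
M_j\ge Y_j/5.
\end{equation}

Call a node a \emph{survivor} if it is live at the end of the game, or was killed by a cut of level at least $j$. Let $Z$ be the total number of nodes killed by such cuts, so that there are $n+Z$ survivors. Call a survivor \emph{exceptional} if it is a fork of level at least $j$, or a corridor node of level greater than $j$.

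An exceptional node belongs either to the initial gadget or to a gadget planted by a cut of some level $i\ge j$. By \eqref{eq:size}, such a cut plants at most $5\cdot4^i$ forks and corridor nodes, which is the number of nodes it kills. So there are at most $5\cdot4^h+Z$ exceptional nodes.

Every other survivor was first visited during a sojourn at level $j$. It counts toward the final load of that sojourn, since any cut of level at least $j$ ends the sojourn in progress. Therefore
\[
Y_j\ge(n+Z)-(5\cdot4^h+Z)\ge n/2,
\]
and \eqref{eq:toll} gives $M_j\ge n/10$.
\end{proof}

\section{Logarithmic memory}\label{sec:memory}

\begin{theorem}\label{thm:memory}
With $\Ocal(\log n)$ words of memory, the $n$-th smallest key can be found deterministically in $\Ocal(n\log^3n)$ moves, and by a randomized algorithm in $\Ocal(n\log^2n)$ expected moves.
\end{theorem}

We use one external result, the quantile summary of Greenwald and Khanna \cite{GK01}, in the following form. A deterministic algorithm can read $m$ distinct keys once, using $\Ocal(\log m)$ keys and counters, and then output one of them that has at most $3m/4$ of the keys on either side.

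\subsection{Intervals and phases}

\textit{Intervals.} Let $T_\lambda$ be the subtree of nodes with key at most $\lambda$. An \emph{interval} $I=(p,q]$ is the set of tokens after $p$, up to and including $q$. It is \emph{anchored} at $\kappa$ if $p$ and $q$ are tokens of $T_\kappa$. For $\lambda\ge\kappa$, let $N_I(\lambda)\le\infty$ be the number of tokens of $T_\lambda$ in $I$.

A node outside $T_\kappa$ has no token of $T_\kappa$ in its subtree. So either all tokens of that subtree are in $I$, or none is. In the first case we say that the node and its key \emph{lie in} $I$. Thus each key in $(\kappa,\lambda]$ that lies in $I$ adds exactly $2$ to $N_I(\lambda)$. The interval is \emph{fertile} if some node outside $T_\kappa$ lies in it.

A token is stored as a key and a bit. The next and the previous token of $T_\lambda$ can be found in $\Ocal(1)$ moves by inspecting nearby keys. With $\Ocal(1)$ words, the agent can therefore walk from $p$ along the tour of $T_\lambda$, for a given number of tokens or until it meets $q$, and then walk back.

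\textit{Phases.} A \emph{process} owns a fertile interval $I$ and a \emph{pivot} $\kappa$, such that $I$ is anchored at $\kappa$ and $N_I(\kappa)$ is finite. It raises its pivot in \emph{phases}. The \emph{size} $S$ of a phase is the value of $N_I(\kappa)$ at its start. Its \emph{target} $\tau$ is the $\lceil S/8\rceil$-th smallest key in $I$ above the starting pivot. The phase ends when the pivot equals $\tau$, and the next phase then has size
\[
S^+=N_I(\tau)=S+2\lceil S/8\rceil\in\left[\tfrac54S,\ \tfrac54S+2\right].
\]
The target is not known in advance. However, $\lambda<\tau$ holds if and only if $N_I(\lambda)<S^+$, and a key $\lambda$ lying in $I$ equals $\tau$ if and only if $N_I(\lambda)=S^+$. Both conditions can be checked by a walk of $\Ocal(S)$ moves.

\begin{lemma}\label{lem:search}
During a phase of size $S=\Ocal(n)$, let $J\subseteq I$ be anchored at the current pivot $\kappa$, and let $\lambda\geq\kappa$ satisfy $N_J(\lambda)=\Ocal(S)$. With $\Ocal(S\log n)$ moves and $\Ocal(\log n)$ words, one can decide whether $\tau$ is among the keys in $(\kappa,\lambda]$ that lie in $J$, and find it if so.
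\end{lemma}
\begin{proof}
We narrow down the candidates as in \cite{MP80}, describing the remaining ones by a range of keys. In each round, one walk through $J$ along $T_\lambda$ feeds the candidates to the quantile summary. We compare its output with $\tau$. If they differ, we discard the output and all candidates on the wrong side of it. There are $\Ocal(\log n)$ rounds of $\Ocal(S)$ moves each.
\end{proof}

\subsection{The algorithm}

A process is advanced by calls to a routine $\Step$, which starts and ends with the agent at the left end of its interval. Let $B$ be a sufficiently large constant multiple of $\lceil\log_2n\rceil$.

A phase of size $S<20$ takes a single $\Step$ of $\Ocal(1)$ moves. It raises the pivot $\lceil S/8\rceil$ times, each time to the smallest key of a frontier node of $T_\kappa$ that lies in $I$.

A phase of size $S\ge20$ first splits $I$ at a token of $T_\kappa$ into two \emph{halves}, containing $\lfloor S/2\rfloor$ and $\lceil S/2\rceil$ tokens of $T_\kappa$. It then tries the fertile halves one after the other. The deterministic algorithm starts with the left half, and the randomized algorithm uses a uniformly random order. Each $\Step$ of the phase does the following.
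\begin{enumerate}
\item If there is no \emph{child} process, create one on the next fertile half $J$, with the current pivot $\kappa$.
\item Walk to the left end of $J$ along $T_\kappa$ and run a \emph{batch}: call the child's $\Step$ repeatedly, until these calls have used at least $BS$ moves or the child has just finished a phase. Walk back, and let $\lambda$ be the child's pivot.
\item If $\lambda<\tau$, the batch \emph{passes}. Set $\kappa=\lambda$ and keep the child for the next $\Step$.
\item Otherwise the batch \emph{fails}. Discard the child and apply Lemma~\ref{lem:search} to $J$ and $\lambda$. If this finds $\tau$, set $\kappa=\tau$ and end the phase.
\end{enumerate}
The target lies in one of the two halves, and the phase ends when a batch fails in that half.

The main process owns the interval from the first to the last token of the root, and its initial pivot is the root's key. Here $N_I(\kappa)=2|T_\kappa|-1$. We call its $\Step$ until $N_I(\kappa)\ge2n-1$. All its phases have size less than $2n$, so at this point $|T_\kappa|=\Ocal(n)$. The search of Lemma~\ref{lem:search}, with $2n-1$ in place of $S^+$, then finds the $n$-th smallest key.

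\subsection{Cost of a phase}

\begin{lemma}\label{lem:step}
In a phase of size $S\ge20$, every phase of a child has size at most $\frac45S$, and each child starts at most three phases. Moreover, there is an absolute constant $c$ such that a $\Step$ in any phase of size $S$ uses at most $cBS$ moves, and at most $cS$ moves outside its batch if that batch passes.
\end{lemma}
\begin{proof}
A batch ends whenever the child finishes a phase. Every phase of a child therefore starts at a pivot $\lambda<\tau$, for which $N_I(\lambda)\le S^+-2\le\frac54S$. The other half contains at least $\lfloor S/2\rfloor$ of these tokens. So the child's phase has size at most $\frac34S+\frac12\le\frac45S$. The first phase of a child has size at least $\lfloor S/2\rfloor\geq0.475\,S$, and $0.475\cdot(5/4)^3>4/5$, so there is no fourth phase.

It follows that the child's pivot always satisfies $N_J(\lambda)\le S+2$, as needed for Lemma~\ref{lem:search}. Apart from the batch and that search, a $\Step$ uses $\Ocal(S)$ moves. Let $t(S)$ be the maximum cost of a $\Step$ in a phase of size at most $S$. Then $t(S)\le BS+t(\frac45S)+\Ocal(S\log n)$, and hence $t(S)=\Ocal(BS)$.
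\end{proof}

The \emph{height} of a phase is the least integer $h\ge0$ with $S<20\cdot(5/4)^h$. By Lemma~\ref{lem:step}, the phases of a child have smaller height than the current phase of its parent. Let $\rho=1$ for the deterministic algorithm and $\rho=4/5$ for the randomized one. Define nondecreasing sequences by $\alpha_0=0$, $\beta_0=8cB$ and
\begin{equation}\label{eq:recurrence}
\alpha_h=\Bigl(1+\frac cB\Bigr)(\alpha_{h-1}+5\beta_{h-1}),\qquad
\beta_h=\Bigl(1+\frac cB\Bigr)\rho\,\beta_{h-1}+8cB.
\end{equation}

For a phase or a process that starts at pivot $\kappa_0$, and for $\theta>\kappa_0$, the \emph{cost of reaching} $\theta$ is the number of moves in its $\Step$s, up to and including the first one after which the pivot is at least $\theta$. Let $\Delta$ be twice the number of keys in its interval that lie strictly between $\kappa_0$ and $\theta$.

\begin{lemma}\label{lem:phase}
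The following bounds hold, in expectation for the randomized algorithm.
\begin{enumerate}[label=(\alph*)]
\item For a phase of size $S$ and height at most $h$, and $\theta\le\tau$, the cost of reaching $\theta$ is at most $\alpha_h\Delta+\beta_hS$.
\item Suppose that the first phase of a process has size $S$, that $\Delta$ is finite, and that all its phases starting below $\theta$ have height at most $h$. Then the cost of reaching $\theta$ is at most $(\alpha_h+5\beta_h)\Delta+\beta_hS$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that (a) implies (b) for the same $h$. The sizes and targets of the phases of a process do not depend on random choices. Apply (a) to each phase that starts below $\theta$, using $\theta$ for the last one and the phase's own target for the others. The resulting values of $\Delta$ sum to at most that of the process. Each phase before the last has size at most four times the amount by which it increases $N_I$, so these sizes sum to at most $4\Delta$. The last phase has size at most $S+\Delta$. Summing gives (b).

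We prove (a) by induction on $h$. A phase of height $0$ is a single $\Step$ and is covered by Lemma~\ref{lem:step}. Consider a phase of size $S\geq20$ and height at most $h$. For a half $J$, let $S_J$ and $\Delta_J$ be its contributions to $S$ and $\Delta$.

Suppose that a child is created on $J$ while the pivot is still below $\theta$, and let $C_J$ be its cost of reaching $\theta$. Its initial size is $S_J+e$ for some $e\geq0$, and its own value of $\Delta$ is $\Delta_J-e$. As in the proof of Lemma~\ref{lem:step}, its phases that start below $\theta\le\tau$ have height at most $h-1$. Conditionally on the past, (b) gives
\begin{equation}\label{eq:child}
\mathbb E[C_J]\le(\alpha_{h-1}+5\beta_{h-1})\Delta_J+\beta_{h-1}S_J.
\end{equation}

Consider the batch in which the child reaches $\theta$. After it, either the parent has reached $\theta$ or the child is discarded. The $\Step$ containing this batch costs at most $cBS$. All earlier batches of this child pass. They use at most $C_J$ moves in total, and there are at most $C_J/(BS)+3$ of them. By Lemma~\ref{lem:step}, the $\Step$s devoted to $J$ cost at most
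\begin{equation}\label{eq:half}
(1+c/B)\,C_J+4cBS.
\end{equation}

For the deterministic algorithm, summing \eqref{eq:child} and \eqref{eq:half} over the two halves proves (a). The randomized algorithm tries the half containing $\tau$ first with probability at least $1/2$, and then never uses the other half. The expected sum of $S_J$ over the halves it uses is therefore at most $S/2+\lceil S/2\rceil/2\le\frac45S$. This gives the factor $\rho$ in \eqref{eq:recurrence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:memory}]
All phases have height at most $H=\Ocal(\log n)$, so $(1+c/B)^H=\Ocal(1)$. For the deterministic algorithm, \eqref{eq:recurrence} gives $\beta_H=\Ocal(BH)$. For the randomized one, choose $B\ge8c$, so that $(1+c/B)\rho\le9/10$ and $\beta_H=\Ocal(B)$. In both cases $\alpha_H=\Ocal(H\beta_H)$.

Apply Lemma~\ref{lem:phase}(b) to the main process, with $\theta$ the $n$-th smallest key, $S=1$ and $\Delta\le2n$. This gives $\Ocal(n\log^3n)$ and $\Ocal(n\log^2n)$ moves respectively. The final search adds $\Ocal(n\log n)$.

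At any time, the existing processes form a chain of length at most $H+1$. Each stores a constant number of tokens, keys and counters. At most one search is in progress, and it uses $\Ocal(\log n)$ words.
\end{proof}

\appendix
\section{General trees and unknown thresholds}\label{ap:general}

Consider a rooted tree with finite degrees, whose nodes have priorities that do not decrease along downward paths. On visiting a node, the agent sees its priority and its outgoing edges.

\begin{corollary}
There is a deterministic strategy with the following property. For every $\theta$, if the nodes of priority at most $\theta$ are incident to $m<\infty$ edges, then the agent has visited all of them after $\Ocal(m\log(m+2))$ moves.
\end{corollary}
\begin{proof}
The agent simulates a binary heap. A node with $k\ge1$ children is replaced by a chain of $k$ copies of the same priority. The left child of the $i$-th copy is the $i$-th original child, and its right child is the next copy. All missing children are filled with infinite dummy subtrees of priority $+\infty$. Each simulated move costs at most one real move. Ties are broken in favor of the node further left, so that keys strictly increase along downward paths.

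Fix $\theta$, and call a simulated node good if its priority is at most $\theta$. There are at most $2m+1$ good nodes, and each is smaller than every bad node. The analysis in Section~\ref{sec:upper} uses only this order property and the number of good nodes. It shows that $\Run(R)$, started afresh and with no stopping rule, expands all good nodes if $R\ge10(2m+1)$, and that it makes $\Ocal(R\log R)$ moves. The agent executes $\Run(R)$ afresh for $R=2,4,8,\dots$, returning to the root each time. The costs up to the first sufficient value of $R$ sum to $\Ocal(m\log(m+2))$.
\end{proof}

\end{document}
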